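\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\vF}{\mathcal F}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\wt}{\widetilde}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rmk}{Remark}

\begin{document}
\title{Co-Hopfian big mapping class groups in finite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which infinite-type surfaces of finite genus with countably many ends have a co-Hopfian mapping class group. For genus $g$ and space of ends $\omega^\alpha n+1$, this happens exactly when $\alpha$ is finite and either $g\ge2$ or $(g,n)=(0,1)$. Thus the mapping class group of the flute surface is co-Hopfian, and that of the bi-infinite flute is not.

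The negative cases come from grafting a surface at every puncture. The positive cases come from a rigidity theorem, which describes injective homomorphisms in terms of a covering and a cabling. We assume nothing about continuity or about the images of Dehn twists.
\end{abstract}
\maketitle

\section{Introduction and main results}

Surfaces in this article are connected, oriented and second countable, and have no boundary unless we say so. We write $\Map(S)$ for the group of isotopy classes of orientation-preserving homeomorphisms of $S$ that fix the boundary pointwise. This group is called \emph{big} when $S$ has infinite type.

We are concerned with infinite-type surfaces of finite genus that have countably many ends. The space of ends of such a surface is homeomorphic to $\omega^\alpha n+1$, for a countable ordinal $\alpha\geq1$ and an integer $n\ge1$. Together with the genus $g$, these determine the surface \cite{MS,Ric}. We denote it by $S(g,\alpha,n)$ and call $\alpha$ its \emph{rank}. The punctures are the ends of Cantor--Bendixson rank $0$, and exactly $n$ ends have the maximal rank $\alpha$.

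\subsection{The co-Hopfian property}
A group is \emph{co-Hopfian} if all its injective endomorphisms are surjective. Apart from a few small cases, mapping class groups of finite-type surfaces have this property \cite{IM}. Automorphisms of big mapping class groups are induced by homeomorphisms \cite{BDR}, and the corresponding question about injective endomorphisms was raised in \cite[Question 4.5]{AIM} and \cite[Question 5.2]{AV}.

Aramayona, Leininger and McLeay \cite{ALM} showed that the property can fail. They did so for the once-punctured Loch Ness Monster, for a torus minus a Cantor set and a point, and for many pure mapping class groups. In the positive direction they proved, under conditions on the domain, that injections of pure mapping class groups are geometric if they are continuous and preserve Dehn twists. Continuous epimorphisms were later studied in \cite{AD}.

There remains the problem of deciding which big mapping class groups are co-Hopfian. Our first result solves it for all the surfaces $S(g,\alpha,n)$.

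\begin{main}\label{main:class}
The group $\Map(S(g,\alpha,n))$ is co-Hopfian if and only if $\alpha$ is finite and either $g\ge2$ or $(g,n)=(0,1)$. In these cases every injective endomorphism is induced by a homeomorphism, possibly orientation-reversing.
\end{main}

\noindent{\bf Examples.}
\begin{enumerate}
\item The flute surface $\mathbb C\sm\mathbb N=S(0,1,1)$ has co-Hopfian mapping class group.
\item The bi-infinite flute $S(0,1,2)$ does not. A proper self-embedding of its mapping class group is obtained by replacing each puncture with two punctures. In genus one, twelve punctures will do.
\item In infinite rank, each puncture can be replaced with a flute. This is a counterpart to the observation in \cite{AD} that forgetting the punctures of $S(0,\omega,1)$ gives a non-injective epimorphism.
\end{enumerate}

\subsection{Injections between different surfaces}
The positive half of Theorem \ref{main:class} follows from a more general statement. For finite $k$, the \emph{core} of $S(g,k,n)$ is obtained by filling in all ends of rank less than $k$. It has genus $g$ and $n$ punctures.

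\begin{main}\label{main:rigid}
Let $S=S(g,k,n)$ and $S'=S(g',k',n')$, with $k$ and $k'$ finite. Assume that the core of $S'$ has negative Euler characteristic, or that both cores are planes. Let $\phi\colon\Map(S)\to\Map(S')$ be an injective homomorphism. Then $k\le k'$. If $k=k'$, there is a covering map $\pi$ from the core of $S'$ to the core of $S$ such that:
\begin{enumerate}
\item $S'$ is obtained from $\pi^{-1}(S)$ by replacing each puncture with a disk containing a finite, positive number of punctures;
\item for every $f\in\Map(S)$, the class $\phi(f)$ permutes these disks, and becomes a lift of $f$ once they are collapsed to punctures.
\end{enumerate}
\end{main}

So in equal rank the only sources of injections are covers, as in \cite{ALS,ALM}, and cabling, which is familiar from braid groups \cite{CKM}. Proposition \ref{p:flute} raises the rank by one, and so we also obtain:

\begin{cor}
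For $g\ge1$ and finite $k,k'$, the group $\Map(S(g,k,n))$ embeds in $\Map(S(g,k',n))$ if and only if $k\le k'$.
\end{cor}

\begin{rmk}
Big mapping class groups can have discontinuous homomorphisms \cite{BDoR}, so it matters that $\phi$ is arbitrary. The proof looks only at the action of braid commutators. Its main point is that each puncture they move is attached to a single puncture of the domain, in analogy with the description by Chen and Mann \cite{CM} of orbits of homeomorphism groups. After that we use the recent theorem of De Pool, Huxford, Minahan and Schillewaert \cite{DHMS} on homomorphisms between finite braid groups, stated below as Theorem \ref{t:DHMS}. We do not treat infinite genus or uncountable spaces of ends.
\end{rmk}

\noindent{\bf Plan of the paper.} Section \ref{s:prelim} sets up the braid subgroups we need. Section \ref{s:graft} proves the negative half of Theorem \ref{main:class}. Section \ref{s:sets} contains two lemmas on actions on sets, which are used in Section \ref{s:cover} to classify actions by braids. In Section \ref{s:inj} we prove Theorem \ref{main:rigid} and finish the proof of Theorem \ref{main:class}.

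\section{Preliminaries}\label{s:prelim}

We refer to \cite{FM} and \cite{AV} for background. Mapping class groups carry the topology induced by the compact-open topology. The classes that are the identity on a given compact subsurface form an open subgroup of countable index, and these subgroups form a neighborhood basis of the identity.

\subsection{Marked surfaces}
A \emph{marked surface} $(M,P)$ is a non-compact surface $M$ with a closed discrete subset $P$ that accumulates at every end. We put $\Map(M,P)=\Map(M\sm P)$. A \emph{disk} is an embedded closed disk whose boundary misses $P$. An \emph{arc} joins two distinct marked points and is otherwise disjoint from $P$, and $\sigma_a$ is the half twist about the arc $a$. When several isotopy classes of curves or arcs have to be in minimal position at once, we take geodesic representatives.

For $S=S(g,k,n)$, let $P_r$ be the set of ends of rank $r$, and let $S_r$ be the surface obtained by filling in all ends of rank less than $r$. Thus $S_0=S$ and $S_k$ is the core. For $r<k$ the pair $(S_{r+1},P_r)$ is a marked surface, and $S_{r+1}\sm P_r=S_r$.

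\subsection{Braid subgroups}
Fix a marked surface $(M,P)$. \emph{The letter $V$ always denotes a disk with at least five marked points.} Its braid group $B_V$ embeds in $\Map(M,P)$. Let $\Gamma_V$ be the commutator subgroup of $B_V$, which is the kernel of the exponent sum. It is perfect \cite{GL} and contains pseudo-Anosov braids. For $Z\subset M$, let $\Gamma_Z$ be generated by the groups $\Gamma_V$ with $V\subset Z$. The group $\Gamma=\Gamma_M$ is normal in $\Map(M,P)$.

A connected open set $Z$ is \emph{large} if, outside any compact set, it contains disks with arbitrarily many marked points. For instance, $Z$ is large if it contains a neighborhood of an end. For large $Z$ we have:
\begin{itemize}
\item[(B1)] Any disk in $Z$ can be moved off any compact set by an element of $\Gamma_Z$.
\item[(B2)] A product of powers of half twists about arcs in $Z$, with exponents adding up to zero, lies in $\Gamma_Z$.
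\end{itemize}
Both hold because two disjoint disks in $Z$ lie in a common disk in $Z$. For (B1), enlarge the disk, exchange it with a distant disk of the same size, and correct the exponent sum by a half twist inside it. For (B2), note that these half twists normalize $\Gamma_Z$, and write $\sigma_a\sigma_b^{-1}=(\sigma_a\sigma_c^{-1})(\sigma_c\sigma_b^{-1})$ for a distant arc $c$.

\begin{lem}\label{l:swap}
For every disk $N$ there are a disk $U\supset N$ and an element $h\in\Gamma_U$ such that $h(N)\cap N=\emptyset$ and $h^2\in\Gamma_{M\sm N}\cap\Gamma_{M\sm h(N)}$.
\end{lem}

\begin{proof}
Let $N$ contain $m$ marked points. Take for $U$ a round disk containing $N$, a disjoint translate $N'$ of $N$, and three further marked points. Let $s$ exchange $N$ and $N'$ by moving them, without rotation, half way around each other. Let $\tau$ push the first extra point $m$ times around $N$, in the direction opposite to $s$, and let $\sigma$ be a half twist of the other two. Choose $e$ so that $h=s\tau\sigma^e$ has exponent sum zero.

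In a frame moving with $N$, the braid $h^2$ is a braid in the annulus $U\sm N$. Its total winding number around $N$ is zero: the points of $N'$ contribute $m$, and the two copies of $\tau$ contribute $-m$ and $0$. Annular braids of total winding number zero are products of half twists \cite{KP}. So $h^2\in\Gamma_{M\sm N}$ by (B2). Conjugating by $h$ gives the other inclusion.
\end{proof}

\subsection{Finitary actions}
By an action of a group on a surface $S'$ we mean a homomorphism to $\Map(S')$.

\begin{defn}
An action of $\Gamma_Z$ on a set is \emph{finitary} if each point is fixed by $\Gamma_V$ for all $V$ outside some compact set. An action on a surface is \emph{finitary} if each neighborhood of the identity contains the image of $\Gamma_V$ for all $V$ outside some compact set.
\end{defn}

A finitary action on a surface induces finitary actions on its curves, arcs and punctures, and on any surface obtained by filling in an invariant open set of planar ends. By (B1), a normal subgroup of $\Gamma_Z$ containing $\Gamma_V$ for all distant $V$ is the whole group. This gives:

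\begin{lem}\label{l:finite}
If $Z$ is large, every finitary action of $\Gamma_Z$ on a finite set, or on a surface of finite type, is trivial. \qed
\end{lem}

The next lemma will replace continuity. The diagonal argument is familiar from \cite{DNT} and from work on automatic continuity \cite{Mann}.

\begin{lem}\label{l:index}
A subgroup $L$ of countable index in a product $\prod_{i\in\mathbb N}A_i$ contains $[A_i,A_i]$ for some $i$.
\end{lem}

\begin{proof}
Suppose not, and choose $u_i,v_i\in A_i$ with $[u_i,v_i]\notin L$. Split $\mathbb N$ into infinite sets $I_1,I_2,\dots$, let $A^m=\prod_{i\in I_m}A_i$, and list the cosets of $L$ as $L_1,L_2,\dots$. Then $L$ projects onto some $A^m$. Otherwise we could choose $b_m\in A^m$ outside the projection of $L_m$ for each $m$, and $(b_m)$ would lie in no coset.

For this $m$, the subgroup $L\cap A^m$ is normal and of countable index in $A^m$. So two of the uncountably many elements $\prod_{i\in I}u_i$, with $I\subset I_m$, agree modulo this subgroup. Choose an index $i$ at which they differ, and take commutators with $v_i$. We get $[u_i,v_i]\in L$, a contradiction.
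\end{proof}

\subsection{Generating sets}
A simplicial triangulation of $M$ with vertex set $P$ is \emph{fine} if every union of at most four balls of radius $30$ in its $1$-skeleton lies in the interior of a union of disjoint simplicial disks. To obtain one, subdivide each triangle of any triangulation into $m^2$ triangles, with $m$ large, and carry the new vertex set to $P$ by a homeomorphism.

Given a fine triangulation, let $\vF$ be the locally finite family of thin regular neighborhoods of the subtrees with five vertices. We take the neighborhoods of disjoint trees to be disjoint. The following lemma is in the spirit of \cite{Ser}.

\begin{lem}\label{l:gen}
Let $\Delta_1,\dots,\Delta_s$ be disjoint simplicial disks, $s\geq0$. Let $N_i$ be a disk in the interior of $\Delta_i$ containing all its interior vertices, and let $Z=M\sm\bigcup N_i$. Then $\Gamma_Z$ is generated by the groups $\Gamma_V$, where $V\in\vF$ and the tree of $V$ misses the interiors of the $\Delta_i$.
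\end{lem}

\begin{proof}
Let $\mathcal G$ be the graph of edges that miss the interiors of the $\Delta_i$. It is connected, and it cuts $Z$ into triangles and collars of the $N_i$. We first show that, for each arc $a\subset Z$, the half twist $\sigma_a$ lies in the group generated by half twists about edges of $\mathcal G$.

Let $a$ join $p$ to $q$ and be in minimal position with $\mathcal G$. We induct on the number of crossings. If there are none, then $a$ is an edge or is parallel to an edge path along a collar, and the claim is clear. Otherwise $a$ crosses an edge with an endpoint $v\notin\{p,q\}$. Indeed, if it crossed only the edge $pq$, it would have a segment in a triangle on $pq$ that contradicts minimality. Cut $a$ at the crossing nearest to $v$ on that edge, and extend both halves along the edge to $v$. The resulting arcs $b,c$ have fewer crossings, and $\sigma_a=\sigma_b^{\pm1}\sigma_c\sigma_b^{\mp1}$. This proves the claim.

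Let $\Lambda$ be generated by the groups in the statement. It contains $\sigma_e\sigma_f^{-1}$ and $\sigma_e^{-1}\sigma_f$ for adjacent edges $e,f$ of $\mathcal G$, and hence for all edges. Taking $f$ far from a given $V$, we see that $\sigma_e^{\pm1}$ conjugates $\Gamma_V$ into $\Lambda$. So $\Lambda$ is normal, with cyclic quotient, in the group generated by all half twists in $Z$. It therefore contains $\Gamma_Z$.
\end{proof}

\begin{cor}\label{c:gen}
\begin{enumerate}
\item If $N,N'$ are disjoint disks, then $\Gamma=\langle\Gamma_{M\sm N},\Gamma_{M\sm N'}\rangle$.
\item Every disk $N$ lies in a disk $U$ such that $\Gamma=\langle\Gamma_U,\Gamma_{M\sm N}\rangle$, and $\Gamma_{M\sm p}=\langle\Gamma_{U\sm p},\Gamma_{M\sm N}\rangle$ for each marked point $p\in N$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), choose a fine triangulation in which $N$ and $N'$ are neighborhoods of distant edge paths. Each member of $\vF$ misses one of them. For (2), choose it so that $N$ is a neighborhood of an edge path and all members of $\vF$ meeting $N$ lie in one disk $U$. Apply Lemma \ref{l:gen} with $s=0$, and then with $\Delta_1$ the star of $p$.
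\end{proof}

\section{Cabling and grafting}\label{s:graft}

In this section we prove the negative half of Theorem \ref{main:class}. As in the doubling construction of \cite{IM,ALM}, the idea is to make boundary twists cancel.

\subsection{The construction}
Let $S=S(g,\alpha,n)$ and fix a puncture $p$. Let $S^p$ be obtained by removing an open neighborhood of $p$, and let $T\in\Map(S^p)$ be the twist about the boundary circle. Let $X$ be a planar surface with one boundary circle and at least two ends. We write $S[X]$ for the result of replacing a neighborhood of every puncture $q$ of $S$ with a copy $X_q$ of $X$.

\begin{prop}\label{p:graft}
Suppose that $\theta\colon\Map(S^p)\to\Map(X)$ is a homomorphism with $\theta(T)=T_{\partial X}^{-1}$. Then there is an injective, non-surjective homomorphism $\Map(S)\to\Map(S[X])$.
\end{prop}

\begin{proof}
Let $\hat S\subset S[X]$ be the complement of the interiors of the $X_q$, with its boundary circles parametrized by $\partial X$. Let $\hat G$ be the group of isotopy classes of homeomorphisms of $\hat S$ that permute these circles and respect the parametrizations. Capping gives an exact sequence
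\[1\to\prod_q\langle T_q\rangle\to\hat G\to\Map(S)\to1,\]
where $T_q$ is the twist about $\partial X_q$.

Choose $t_q\in\hat G$ taking $\partial X_p$ to $\partial X_q$. For $f\in\hat G$, let $c(f,q)\in\Map(S^p)$ be obtained from $t_{f(q)}^{-1}ft_q$ by capping the other boundary circles with punctured disks. Extend $f$ to $S[X]$ by mapping $X_q$ to $X_{f(q)}$ via $\theta(c(f,q))$. Since $c(ff',q)=c(f,f'(q))\,c(f',q)$, this defines a homomorphism $\hat G\to\Map(S[X])$.

If $f=\prod T_q^{m_q}$, then $c(f,q)=T^{m_q}$, and the twists on the two sides of each $\partial X_q$ cancel. So the homomorphism descends to $\Map(S)$. There it is injective, since collapsing the $X_q$ recovers the original class. It is not surjective, since its image preserves the multicurve $\bigcup\partial X_q$.
\end{proof}

\subsection{Cabling in low genus}

\begin{prop}\label{p:cable}
If $g=1$, or if $g=0$ and $n\ge2$, then $\Map(S)$ is not co-Hopfian.
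\end{prop}

\begin{proof}
If $g=1$, filling in all ends maps $\Map(S^p)$ to the mapping class group $B_3$ of a one-holed torus, and the image of $T$ has exponent sum $m=12$. If $g=0$, filling in all but the $n$ ends of maximal rank maps it to $B_n$, and the image of $T$ has exponent sum $m=n(n-1)$. In both cases we have a homomorphism $w\colon\Map(S^p)\to\ZZ$ with $w(T)=m\geq2$.

Let $X$ be a disk with $m$ punctures, and choose $\rho\in\Map(X)$ with $\rho^m=T_{\partial X}$. Apply Proposition \ref{p:graft} to $\theta(f)=\rho^{-w(f)}$. The surface $S[X]$ is again $S(g,\alpha,n)$.
\end{proof}

\subsection{Grafting flutes}
The next construction turns an action on the line into an action on a planar surface; compare the embeddings of circularly orderable groups in \cite{CC}.

\begin{prop}\label{p:flute}
There is an injective, non-surjective homomorphism from $\Map(S)$ to $\Map(S(g,1+\alpha,n))$. Hence $\Map(S)$ is not co-Hopfian when $\alpha$ is infinite.
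\end{prop}

\begin{proof}
Let $Q$ be the countable set of isotopy classes of embedded paths from a base point on $\partial S^p$ to punctures. Ordering them from left to right gives a linear order invariant under $\Map(S^p)$, and every orbit of the central element $T$ is unbounded in both directions; see \cite{SW}. Give the $T$-orbits positive lengths with sum $1$. Lay out disjoint open intervals $I_a\subset\RR$, $a\in Q$, with these lengths and in this order, so that their union has full measure. Letting $f$ map $I_a$ affinely to $I_{f(a)}$, we obtain an action of $\Map(S^p)$ on $\RR$ in which $T$ is a unit translation.

Consider the open subset
\[X'=\big(\RR/\ZZ\times[0,2)\big)\cup\bigcup_a\big(I_a\times[2,3)\big)\]
of $\RR/\ZZ\times[0,3)$. It deformation retracts to its boundary circle, so it is a half-open annulus. Let $X$ be obtained by removing the center of each rectangle $I_a\times[2,3)$. These centers form a closed discrete set, so $X$ has space of ends $\omega+1$.

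Let $\theta(f)$ send $(t,s)$ to $(f(t),s)$ for $s\ge1$, and to $((1-s)t+sf(t),s)$ for $s\le1$. Up to isotopy this is a homomorphism, and $\theta(T)$ is a boundary twist. Orient $X$ so that $\theta(T)=T_{\partial X}^{-1}$, and apply Proposition \ref{p:graft}. The derived set of the space of ends of $S[X]$ is the space of ends of $S$, so $S[X]=S(g,1+\alpha,n)$.
\end{proof}

\section{Circles and walls}\label{s:sets}

Fix a marked surface $(M,P)$ with a fine triangulation. Given an action of $\Gamma$, we say that $V$ \emph{moves} a point if $\Gamma_V$ does not fix it.

\subsection{Circular orders}
The next proof uses the familiar fact that commuting groups acting on a circle permute the components of each other's supports. Actions of a full big mapping class group on the circle were classified in \cite{CC}.

\begin{lem}\label{l:circle}
A finitary action of $\Gamma$ on a set that preserves a circular order is trivial.
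\end{lem}

\begin{proof}
Suppose that $x$ is not fixed. By (B1), each $\Gamma_V$ fixes some point in the orbit of $x$. If $V$ moves $x$, let $J(V)$ be the maximal interval that contains $x$ and contains no fixed point of $\Gamma_V$. It is $\Gamma_V$-invariant.

Let $V'$ be disjoint from $V$. Then $\Gamma_{V'}$ permutes the maximal intervals without fixed points of $\Gamma_V$. If it does not preserve $J(V)$, then it has no fixed point in $J(V)$, and so $J(V)\subsetneq J(V')$.

Finitely many members of $\vF$ move $x$, and at least one does. Among them choose $V$ with $J=J(V)$ maximal under inclusion. Then $\Gamma_{V'}$ preserves $J$ for every $V'\in\vF$ disjoint from $V$. By Lemma \ref{l:gen}, there is a disk $N\supset V$ such that $\Gamma_{M\sm N}$ preserves $J$.

Take $U$ and $h$ from Lemma \ref{l:swap}, and a point $z$ in the orbit of $x$ that is fixed by $\Gamma_U$. Then $z\notin J$, and $h$ preserves the linear order obtained by cutting at $z$. As $h^2(J)=J$, it follows that $h(J)=J$. So $J$ is also preserved by $\Gamma_{M\sm h(N)}$, and hence by $\Gamma$, by Corollary \ref{c:gen}. This is absurd, since $x\in J$ and $z\notin J$.
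\end{proof}

\subsection{Almost invariant subsets}

\begin{lem}\label{l:wall}
Let $\Omega$ be a set with a transitive finitary action of $\Gamma$, and let $R\subset\Omega$ be infinite with infinite complement. Suppose that $\gamma(R)\triangle R$ is finite for all $\gamma\in\Gamma$, and that $\Gamma_V$ preserves $R$ for all $V$ outside a compact set $K$. Then each point of $\Omega$ is fixed by $\Gamma_{M\sm N}$ for some disk $N$.
\end{lem}

\begin{proof}
Enlarge $K$ to a compact subsurface with no bounded complementary component. A \emph{wall} is a pair $(h(K),h(R))$, where $h$ is a homeomorphism representing an element of $\Gamma$. The wall \emph{misses} a subset of $M$ if $h(K)$ does. Its \emph{value} at $y\in\Omega$ records whether $y\in h(R)$.

A \emph{ray} from a disk is a properly embedded half-line that starts on its boundary and otherwise misses the disk and $P$. By (B1), any finite union of disjoint disks is missed by a wall. So is the union of two disjoint disks with disjoint rays. To see this, follow each ray until it has left $K$ for good, and exchange its disk with a disk of the same size lying beside the ray there.

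\smallskip
\noindent\emph{Step 1. If $V$ moves $y$ and $r$ is a ray from $V$, then all walls missing $V\cup r$ have the same value at $y$.}

Let $(K',R')$ and $(K'',R'')$ be two such walls. The component $Z$ of $M\sm(K'\cup K'')$ containing $V\cup r$ is large. The group $\Gamma_Z$ preserves the finite set $R'\triangle R''$, so it fixes this set pointwise by Lemma \ref{l:finite}. Hence $y\notin R'\triangle R''$.

\smallskip
\noindent\emph{Step 2. If $V$ and $V'$ are disjoint and both move $y$, then all walls missing $V\cup V'$ have the same value at $y$.}

For a ray $r$ from $V$ that misses $V'$, let $s(r)$ be the value given by Step 1. Suppose that $r_1,r_2$ are two such rays and are disjoint. The complement of the thickened line $V\cup r_1\cup r_2$ has no bounded component, so it contains a ray $r'$ from $V'$. For $i=1,2$, choose a wall missing $V\cup r_i\cup V'\cup r'$. Step 1, applied to $V'$, gives $s(r_1)=s(r_2)$.

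The same equality holds if $r_1$ and $r_2$ cross finitely often. Indeed, follow $r_1$ to its first crossing with $r_2$, and then run beside $r_2$. This gives a ray that is disjoint from $r_2$ and crosses $r_1$ fewer times, so we may induct.

Finally, given two walls missing $V\cup V'$, choose for each a ray from $V$ that misses both the wall and $V'$. We may assume that the two rays cross finitely often, by letting one run beside the other from a distant crossing onwards. Step 2 follows.

\smallskip
\noindent\emph{Step 3. Conclusion.}

Suppose that the lemma fails for one point of $\Omega$, and so for all of them. Then each $y$ is moved by three members of $\vF$ at pairwise distance at least $10$. Otherwise the members moving $y$ would lie in two balls of radius $30$, and Lemma \ref{l:gen} would provide the disk $N$.

Let $s(y)$ be the value at $y$ of a wall missing two disjoint members of $\vF$ that move $y$. This does not depend on any choices, by Step 2 and because any four members of $\vF$ are missed by a common wall.

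Let $\gamma\in\Gamma_{V''}$, with $V''\in\vF$. Two of the three members moving $y$ are disjoint from $V''$, and so they also move $\gamma(y)$. A wall missing these two and $V''$ shows that $s(\gamma(y))=s(y)$. Thus $s$ is constant on $\Omega$.

Each wall meets only finitely many members of $\vF$. It follows that there is a finite list of walls such that any two members are both missed by a wall on the list. Hence $s$ agrees with the value of $(K,R)$ outside a finite set. So $R$ or its complement is finite, a contradiction.
\end{proof}

\section{Actions by braids}\label{s:cover}

The purpose of this section is to prove the following.

\begin{thm}\label{t:cover}
Let $(M,P)$ and $(F,X)$ be marked surfaces, with $F$ of finite genus. Assume that $\pi_1(F)$ is non-abelian, or that $M$ and $F$ are both planes. Suppose that $\Gamma=\Gamma_M$ has a non-trivial finitary action on $(F,X)$ whose image in $\Map(F)$ is trivial.

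Then there is a locally finite family of disjoint disks in $F$, called \emph{cables}, each meeting $X$ and together containing $X$, with the following property. After each cable is collapsed to a point, there is a covering map $\pi\colon F\to M$ for which these points form $\pi^{-1}(P)$, and every element of every $\Gamma_V$ acts as its lift supported in $\pi^{-1}(V)$.
\end{thm}

We first pass to the universal cover $(\RR^2,\wt X)$ of $(F,X)$. If $F$ is not a plane, then $\pi_1(F)$ has trivial center, so each element of $\Gamma$ has a unique lift commuting with the deck group. This gives an action on $(\RR^2,\wt X)$, and on every intermediate cover. These actions are finitary. Indeed, if a class is the identity on a connected subsurface carrying a non-abelian subgroup of $\pi_1(F)$, then its lift is the identity on the whole preimage of that subsurface.

Some point of $\wt X$ is not fixed. Otherwise $\Gamma$ would act on $(\RR^2,\Phi)$ for every finite $\Phi\subset\wt X$, and trivially so by Lemma \ref{l:finite}. It would then fix every arc in the cover, and so in $(F,X)$.

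\subsection{Finite orbits}

\begin{lem}\label{l:support}
Each $x\in\wt X$ is fixed by $\Gamma_{M\sm N}$ for some disk $N$.
\end{lem}

\begin{proof}
If $M$ is a plane, this is the definition of a finitary action. So let $\pi_1(F)$ be non-abelian. If $F$ has one end, then it has positive genus, and we replace it by a double cover with two ends. Thus we may assume that $F$ has at least two ends. They are all fixed by $\Gamma$.

Let $\bar x\in X$ be the image of $x$. We first prove the statement for $\bar x$. We may assume that its orbit $\Omega$ is non-trivial, and hence infinite.

We claim that $\Omega$ accumulates at every end $e$ of $F$. If not, fill in all ends and marked points except $e$ and those in the closure of $\Omega$. In the resulting surface $e$ is a puncture fixed by $\Gamma$. The arcs from $e$ to $\Omega$ are circularly ordered by the way their geodesic representatives leave $e$, and $\Gamma$ preserves this order. By Lemma \ref{l:circle} all these arcs are fixed. So $\Omega$ is fixed pointwise, a contradiction.

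Choose a curve separating two ends of $F$, and let $R$ be the set of points of $\Omega$ on one side of it. By the claim, $R$ and its complement are infinite. Since $\Gamma$ fixes the ends of $F$, each set $\gamma(R)\triangle R$ is finite. Lemma \ref{l:wall} now gives a disk $N$ such that $\Gamma_{M\sm N}$ fixes $\bar x$.

This group acts on the fiber over $\bar x$ and commutes with the deck group. For distant $V$, the group $\Gamma_V$ fixes $x$, and hence the whole fiber. By (B1), so does $\Gamma_{M\sm N}$.
\end{proof}

\begin{lem}\label{l:link}
If $x\in\wt X$ is fixed by $\Gamma_{M\sm V}$, then its $\Gamma_V$-orbit is finite.
\end{lem}

\begin{proof}
Suppose that the orbit $O_1$ is infinite. Apply Lemma \ref{l:swap} to $V_1=V$, and put $V_2=h(V_1)$ and $O_2=h(O_1)$. Choose two more $\Gamma$-translates $V_3,V_4$ of $V$, disjoint from $U$ and from each other, and let $O_3,O_4$ be the corresponding translates of $O_1$. The group $\Gamma_{M\sm V_i}$ fixes $O_i$ pointwise, and $\Gamma_{V_i}$ is transitive on $O_i$. In particular the $O_i$ are disjoint. The element $f=h^2$ fixes every $O_i$ pointwise and commutes with every $\Gamma_{V_i}$.

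Choose an isotopy $f_t$ of $\RR^2$ from the identity to $f$. For distinct marked points $y,z$ fixed by $f$, let $\lk(y,z)$ be the winding number of the loop $f_t(y)-f_t(z)$. A different isotopy changes all these numbers by the same constant. So their differences depend only on the mapping class, and are natural under conjugation. Conjugating by $\Gamma_{V_i}\times\Gamma_{V_j}$, which fixes the other two orbits pointwise, we see that $\lk$ takes a constant value $\lambda_{ij}=\lambda_{ji}$ on $O_i\times O_j$.

Let $c$ be a path from $y$ to $y'$. Up to sign, $\lk(y,z)-\lk(y',z)$ is the winding number of the loop $c\cdot f(c)^{-1}$ around $z$, so it vanishes for all but finitely many $z$. Since $O_2$ and $O_3$ are infinite, we get $\lambda_{12}=\lambda_{23}=\lambda_{34}$.

Now take for $f_t$ an isotopy from the identity to $h$, run twice. The class $h$ exchanges $x\in O_1$ with $h(x)\in O_2$, so $\lambda_{12}$ is odd. It fixes $O_3$ and $O_4$ pointwise, so $\lambda_{34}$ is even. This is a contradiction.
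\end{proof}

\subsection{Sheets}
We will use the following theorem.

\begin{thm}[{\cite[Theorem B]{DHMS}}]\label{t:DHMS}
Let $\ell\ge5$ and $m\ge3$. Suppose that a homomorphism $B_\ell\to B_m$ has non-cyclic image and preserves no non-empty multicurve in the $m$-punctured disk. Then $m=\ell$, and the homomorphism agrees with an automorphism modulo the center.
\end{thm}

Automorphisms of $B_\ell$ are induced by homeomorphisms \cite{DG}. Also, every homomorphism from $B_\ell$ to $B_m$ modulo its center lifts to $B_m$, because $H^2(B_\ell;\ZZ)=0$ \cite{Arn}.

\begin{defn}
Let $\Gamma_V$ act on a marked surface. A \emph{sheet over $V$} is an invariant disk $J$ with an invariant family of disjoint subdisks, its \emph{cables}, each containing a marked point and together containing all marked points of $J$. We require that, once the cables are collapsed to marked points, there is a homeomorphism of marked disks $J\to V$ that is $\Gamma_V$-equivariant up to isotopy. Isotopies need not fix the boundary. The complement of the cables in $J$ is its \emph{body}.
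\end{defn}

By \cite{MM} we may fix $h_V\in\Gamma_V$ that moves every vertex of the arc and curve graph of $V\sm P$ a distance at least $3$. Sheets have the following properties.
\begin{itemize}
\item[(S1)] A $\Gamma_V$-invariant multicurve or proper line does not cut the body of a sheet over $V$, since its projection to the body would be invariant under $h_V$.
\item[(S2)] Two sheets over $V$ are equal or disjoint, and a sheet determines its cables and its map to $V$ up to isotopy. This follows from (S1), the transitivity of $\Gamma_V$ on the cables, and the triviality of the centralizer of $\Gamma_V$ among mapping classes of $V$.
\item[(S3)] If $V'\subset V$, the part of a sheet over $V$ that lies over $V'$ is a sheet over $V'$.
\end{itemize}

\begin{lem}\label{l:sheet}
Let $V\subset U$ be disks, let $a$ be an arc in $V$, and let $c$ be an arc in $U\sm V$. Suppose that $\Gamma_U$ acts on a marked plane $(\RR^2,X_0)$, with finite orbits on $X_0$. If $x\in X_0$ is moved by $V$ and fixed by $\sigma_a\sigma_c^{-1}$, then $x$ lies in a sheet over $V$.
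\end{lem}

\begin{proof}
Write $e$ for the exponent sum. The map $b\mapsto b\,\sigma_c^{-e(b)}$ embeds $B_V$ in $\Gamma_U$, and its image $B$ is generated by $\Gamma_V$ and $\sigma_a\sigma_c^{-1}$. Choose disks $\Delta,\Delta',\Delta''$ in the plane such that
\[Bx\subset\Delta,\qquad\Delta\cup h_V(\Delta)\subset\Delta',\qquad\Delta'\cup b(\Delta')\subset\Delta''\]
for all $b$ in a finite generating set of $B$. Let $\Phi$ be a finite $B$-invariant subset of $X_0$ containing $X_0\cap\Delta''$.

We first work in $(\RR^2,\Phi)$. Let $J$ be a minimal $B$-invariant disk containing $x$; it has at least two marked points. Consider the $B$-invariant families of at least two disjoint disks in $J$, each meeting $\Phi$, that cover $J\cap\Phi$. Choose one with the least number $m$ of members. Collapsing them gives a homomorphism from $B$ to $B_m$ modulo its center that preserves no multicurve. Lift it to $B_m$.

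If the image were cyclic, then $\Gamma_V$ would preserve each member of the family. So $B$ would preserve the member containing $x$, against the minimality of $J$. Therefore $m\ge3$, and Theorem \ref{t:DHMS} shows that $J$ is a sheet over $V$ in $(\RR^2,\Phi)$.

We claim that $J$ is isotopic into $\Delta'$. A disk containing $Bx$ meets every cable, so either it contains $J$ or its boundary cuts the body of $J$. If the claim fails, then $\partial\Delta$, $h_V(\partial\Delta)$ and $\partial\Delta'$ all cut the body. The first two are disjoint from the third, contradicting the choice of $h_V$.

So $J$ and its images under the generators of $B$ lie in $\Delta''$, where no marked point has been forgotten. Curves and arcs in $\Delta''$ that are isotopic in $(\RR^2,\Phi)$ are isotopic in $\Delta''$. Hence $J$ is also a sheet in $(\RR^2,X_0)$.
\end{proof}

\begin{prop}\label{p:atom}
If $x\in\wt X$ is not fixed by $\Gamma$, there is a unique $p(x)\in P$ such that $\Gamma_{M\sm p(x)}$ fixes $x$.
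\end{prop}

\begin{proof}
Uniqueness follows from Corollary \ref{c:gen}(1). Take $N$ from Lemma \ref{l:support} and $U_1\supset N$ from Corollary \ref{c:gen}(2), with at least five marked points in $U_1\sm N$. Then $U_1$ moves $x$. Let $D$ be an open regular neighborhood of the union of $U_1$ and a proper half-line that starts on $\partial U_1$ and runs through infinitely many marked points. Exhaust $D$ by disks $U_1\subset U_2\subset\cdots$, adding at least two marked points each time.

Let $X_0=\Gamma_D\,x$, and forget the other points of $\wt X$. By Lemma \ref{l:link}, every $\Gamma_{U_i}$ has finite orbits on $X_0$. By (B2), Lemma \ref{l:sheet} applies with $a\subset U_1\sm N$. So $x$ lies in a sheet $J_i$ over $U_i$, in a cable $C_i$ over some $p_i\in P$. We have $p_i\in N$, since $\Gamma_{U_i\sm N}$ fixes $x$ and moves every marked point of $U_i\sm N$.

By (S2) and (S3), $J_i$ is the part of $J_{i+1}$ over $U_i$. Hence $C_i=C$ and $p_i=p$ do not depend on $i$. The finite set $C\cap X_0$ is thus invariant under $\Gamma_{D\sm p}$, and so is fixed pointwise by Lemma \ref{l:finite}. By the choice of $U_1$, the group $\Gamma_{M\sm p}$ fixes $x$.
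\end{proof}

\subsection{The covering}

\begin{proof}[Proof of Theorem \ref{t:cover}]
We work in $(\RR^2,\wt X)$. The map $x\mapsto p(x)$ is equivariant, so $V$ moves $x$ exactly when $p(x)$ is defined and lies in $V$. By Lemma \ref{l:link}, every $\Gamma_V$ has finite orbits on $\wt X$. By Lemma \ref{l:sheet}, each point $x$ moved by $V$ lies in a sheet over $V$. It lies in the cable over $p(x)$, since $\Gamma_V\cap\Gamma_{M\sm p(x)}$ fixes no other marked point of $V$. We record three consequences.

First, if $V\subset U$, then every sheet over $V$ is part of a sheet over $U$, by (S2) and (S3).

Second, let $V$ and $V'$ be disjoint. The group $\Gamma_{V'}$ commutes with $\Gamma_V$ and fixes the marked points of each sheet over $V$. By (S2), it preserves that sheet and acts trivially on its body. By (S1) and symmetry, and because they share no marked point, sheets over $V$ are disjoint from sheets over $V'$.

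Third, fix a fine triangulation of $M$. Then the sheets over the members of $\vF$ form a locally finite family. To see this, let $\Delta$ be a disk in the plane containing a marked point. For distant $V$, the group $\Gamma_V$ fixes $\partial\Delta$ and the marked points in $\Delta$, so the sheets over $V$ miss $\Delta$. For any given $V$, the curve $\partial\Delta$ cuts at most $i(\partial\Delta,h_V(\partial\Delta))$ bodies, and only finitely many sheets lie inside $\Delta$ or contain it.

For each edge $e$ choose $V_e\in\vF$ containing it. Each sheet over $V_e$ contains a lift of $e$, which joins two cables. Two disks $V_e,V_f$ are disjoint or lie in a common disk. So, by the first two observations, any two cables are equal or disjoint, and after collapsing the cables, distinct lifts have disjoint interiors.

Given a vertex $p$, choose a disk containing $V_e$ for every edge $e$ of the star of $p$. The sheets over this disk show that each cable over $p$ is surrounded by a lifted copy of the star. Thus the lifted triangles fill an open subset of the collapsed plane, and the evident map $\pi$ from this subset to $M$ is a covering. The subset is non-empty, and it is closed by local finiteness. So it is the whole plane.

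The first two observations also show that, for $V\in\vF$, each element of $\Gamma_V$ acts on the lifted edges as its lift supported in $\pi^{-1}(V)$. These elements generate $\Gamma$, so every element of $\Gamma$ acts by lifting its braid.

Finally, the deck group of $\RR^2\to F$ commutes with $\Gamma$. By (S2) it permutes the cables and lifted edges compatibly with $\pi$. It is torsion-free and acts freely on $\wt X$, so it acts freely on the cables. Hence the cables and $\pi$ descend to $F$.
\end{proof}

\begin{rmk}
In Theorem \ref{t:cover}, the sheets over $V$ are exactly the components of $\pi^{-1}(V)$. By (S2), they and their maps to $V$ are determined by the action of $\Gamma_V$. We refer to this as the \emph{naturality} of $\pi$.
\end{rmk}

\section{Injective homomorphisms}\label{s:inj}

\subsection{Braiding ends of higher rank}
Let $S=S(g,k,n)$. Let $\Gamma^0\triangleleft\Map(S)$ be the group $\Gamma$ of the marked surface $(S_1,P_0)$.

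Now let $1\le r<k$. By the classification of surfaces, $S$ is obtained from $S_{r+1}$ by replacing a small disk about each $p\in P_r$ with a copy $D_p$ of one fixed disk, punctured along a copy of $\omega^r+1$. Choose a nowhere vanishing vector field on $S_{r+1}$. We may carry the blocks $D_p$ along any braid, keeping them parallel to the field. This lifts the group $\Gamma$ of $(S_{r+1},P_r)$ to a subgroup $\Gamma^r<\Map(S)$, in such a way that $\Gamma^r_V$ is supported in $V$.

\begin{lem}\label{l:auto}
Every homomorphism $\phi\colon\Map(S)\to\Map(S')$ restricts to a finitary action of each $\Gamma^r$.
\end{lem}

\begin{proof}
Otherwise there are an open subgroup $H<\Map(S')$ and a locally finite sequence of disjoint disks $V_i$ with $\phi(\Gamma^r_{V_i})\not\subset H$. The lifts of the groups $B_{V_i}$ extend to an embedding of $\prod_iB_{V_i}$ in $\Map(S)$. Since $H$ has countable index, this contradicts Lemma \ref{l:index}.
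\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{main:rigid}]
Through $\phi$, the group $\Map(S)$ acts on every $S'_j$. Each $\Gamma^r$ acts non-trivially on $S'_0$, because $\phi$ is injective. It acts trivially on $S'_{k'}$, by Lemmas \ref{l:finite} and \ref{l:auto}. Let $j(r)\le k'-1$ be the largest $j$ such that $\Gamma^r$ acts non-trivially on $S'_j$.

\smallskip
\noindent\emph{Step 1. We have $j(0)<j(1)<\dots<j(k-1)$, and Theorem \ref{t:cover} applies to the action of each $\Gamma^r$ on $S'_{j(r)}$.}

We argue by downward induction on $r$. Put $j=j(r)$, $M=S_{r+1}$ and $F=S'_{j+1}$. The group $\pi_1(F)$ is non-abelian unless both cores are planes and $j=k'-1$. In that case $r=k-1$ by induction, so $M$ and $F$ are planes. Thus Theorem \ref{t:cover} applies, and gives cables and a covering $\pi\colon F\to M$.

Suppose $r\geq1$. Fix $p\in P_r$, and a punctured-disk neighborhood $Z$ of the end $p$ of $S_r$, so small that $\Lambda=\Gamma^{r-1}_Z$ is supported in $D_p$. Then $\Lambda$ commutes with $\Gamma^r_V$ whenever $p\notin V$. By naturality, $\Lambda$ acts on the lifts of the arcs missing $p$ through deck transformations of the connected cover $\pi^{-1}(M\sm p)$.

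For distant $V\subset Z$, the group $\Gamma^{r-1}_V$ fixes a given lift, so its deck transformations are trivial. By (B1) the same holds for all of $\Lambda$. Hence $\Lambda$ preserves every cable and acts trivially once the cables are collapsed. It therefore preserves each member of an exhaustion of $S'_j$ by finite-type subsurfaces, and so acts trivially on $S'_j$ by Lemma \ref{l:finite}. Every $\Gamma^{r-1}_V$ is conjugate into $\Lambda$ within $\Gamma^{r-1}$. So $j(r-1)<j$, which completes Step 1.

It follows that $k\le k'$. From now on let $k=k'$, so that $j(r)=r$ for all $r$.

\smallskip
\noindent\emph{Step 2. The cables.}

Theorem \ref{t:cover}, applied to $\Gamma^0$, gives cables in $S'$ and a covering $\pi\colon S'_1\to S_1$. For $f\in\Map(S)$, the class $\phi(f)$ conjugates the action of $\Gamma^0_V$ to that of $\Gamma^0_{f(V)}$. By naturality, it permutes the cables and takes the lifts of each arc $a$ to the lifts of $f(a)$. So after collapsing the cables it is a lift of $f$. It remains to extend $\pi$ to the cores.

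\smallskip
\noindent\emph{Step 3. Let $1\le r<k$, and let $\pi\colon S'_r\to S_r$ be a covering such that each $\phi(f)$ acts on $S'_r$ as a lift of $f$. Then $\pi$ extends to a covering $S'_{r+1}\to S_{r+1}$.}

Put $M=S_{r+1}$. Theorem \ref{t:cover}, applied to the action of $\Gamma^r$ on $S'_r$, gives new cables and a covering $\varpi\colon S'_{r+1}\to M$. Let $x$ be a puncture of $S'_r$, in a cable over $p\in P_r$. It is fixed by $\Gamma^r_{M\sm p}$. So $\pi$ takes the loop around $x$ to a non-trivial closed curve of $S_r$ fixed by $\Gamma^r_{M\sm p}$. Such a curve cuts no disk $V$ missing $p$, and does not go around another puncture, so it is a power of the loop around $p$. Thus $\pi$ maps a neighborhood of $x$ onto a neighborhood of $p$, with some finite degree $m$.

Let $a$ be an arc from $p$ to $q\in P_r$. The perfect group $\Gamma^r_{M\sm a}$ permutes cyclically the $m$ lifts of $a$ under $\pi$ that start at $x$, so it fixes each of them. By (S1), these lifts miss the bodies of all sheets over disks disjoint from $a$. They therefore lie in the disk made up of one $\varpi$-lift of $a$ and its two cables. In particular each of them ends at a puncture, which lies in the cable over $q$.

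Suppose $m\geq2$. Take a second arc $b$ from $p$ to $q'\neq q$, meeting $a$ only at $p$. The $\pi$-lifts of $a$ and $b$ alternate around $x$. Close up two consecutive lifts of $a$ inside the cable over $q$, and two consecutive lifts of $b$ inside the cable over $q'$. We obtain two loops, in a single sheet, that meet only at $x$ and cross there. This is impossible in a disk. So $m=1$.

Now lift, under $\pi$, a triangulation of $M$ with vertex set $P_r$. We have shown that an edge starting at a puncture of $S'_r$ also ends at one. By connectedness, all vertices of all lifted triangles are punctures, and $\pi$ has degree one at each of them. This proves Step 3.

The classes $\phi(f)$ act on $S'_{r+1}$ as lifts under the extended covering. So Step 3 can be repeated until we reach the cores.
\end{proof}

\subsection{The co-Hopfian cases}

\begin{proof}[Proof of Theorem \ref{main:class}]
Propositions \ref{p:cable} and \ref{p:flute} cover the negative cases. So let $S=S(g,k,n)$, with $k$ finite and either $g\ge2$ or $(g,n)=(0,1)$. Let $\phi$ be an injective endomorphism of $\Map(S)$, and let $\pi\colon S_k\to S_k$ be the covering given by Theorem \ref{main:rigid}.

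We first show that $\pi$ has degree one. This is clear if the core is a plane. For $g\ge2$, give the base a hyperbolic metric of finite area. If the degree were infinite, the cover, having finite type, would have a non-zero finite number of funnels. The geodesics bounding them project to a finite set of closed geodesics, which is invariant under every mapping class that lifts. But every pure mapping class of $S_k$ is induced by an element of $\Map(S)$, and so lifts. Taking a pseudo-Anosov class gives a contradiction. So the degree is finite, and Euler characteristic shows that it is one.

We may therefore identify the target with $S[X]$, where $X$ is a disk with $m\geq1$ punctures, in such a way that $\phi(f)$ induces $f$ when the copies of $X$ are collapsed. The number $m$ is the same for all cables, since $\Map(S)$ is transitive on punctures. It remains to show that $m=1$.

Suppose $m\geq2$, and use the notation of Section \ref{s:graft}. Let $\tilde f\in\Map(S^p)$ have image $f\in\Map(S)$. Collapse every cable except $X_p$. Then $\phi(f)$ becomes a mapping class of $S^p\cup X_p$ that is the union of $\tilde f$ and a unique braid $\theta(\tilde f)\in B_m$. The map $\theta$ is a homomorphism, and $\theta(T)=T_{\partial X}^{-1}$. Composing with the exponent sum, we get a homomorphism $w\colon\Map(S^p)\to\ZZ$ with $w(T)=-m(m-1)\ne0$.

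If $g\ge2$, then $T$ is a boundary twist of a compact subsurface of genus $g$ with two boundary components. The mapping class group of that subsurface has finite abelianization \cite{Kor}, so $w(T)=0$.

If $(g,n)=(0,1)$, then for every $d\geq1$ the ends of $S$ can be arranged on the sphere so as to be invariant under a rotation of order $d$ about $p$ and the end of rank $k$. This rotation gives a $d$-th root of $T$ in $\Map(S^p)$. So every $d$ divides $w(T)$, and again $w(T)=0$.

In both cases we have a contradiction. Hence $m=1$, and $\phi$ is induced by a homeomorphism. In particular it is surjective.
\end{proof}

\end{document}
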